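\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\P}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\C}{\mathbb C}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Twisted Cotangent Bundles and Hilbert Squares\\ of Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X\subseteq\P^N$ be a general complete intersection of dimension $n>N/2$. We show that the smallest twists for which the cotangent bundle of $X$ is nef, and for which it is pseudoeffective, both tend to $2n/N$ as the degrees of the equations grow. This gives an asymptotically sharp counterpart of Debarre's conjecture in small codimension, and an asymptotically sharp vanishing theorem for twisted symmetric differentials. We also determine the limits of the nef and pseudoeffective cones of the Hilbert scheme of two points on $X$.
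\end{abstract}

\section{Introduction}

The positivity of the cotangent bundle controls much of the geometry of a complex projective variety, and complete intersections are the basic test case. Let $X\subseteq\P^N$ be a smooth complete intersection of dimension $n$, codimension $c\geq1$, and multidegree $(d_1,\dots,d_c)$, and put $d=\min d_i$. Write $\xi$ for the tautological class on the bundle $\P(\Omega_X)$ of one-dimensional quotients, and $H$ for the hyperplane class. For a real number $t$, we call $\Omega_X(t)$ ample, nef, or pseudoeffective if $\xi+tH$ is so. The problem is to find the values of $t$ for which these properties hold.

In large codimension no twist is needed. Debarre \cite{Debarre} conjectured that $\Omega_X$ is ample when $c\geq n$ and $X$ is general of large multidegree, and this was proved by Brotbek and Darondeau \cite{BrD} and by Xie \cite{Xie}.

The range $c<n$, which contains all hypersurfaces of dimension at least two, is different. Schneider \cite{Schneider} showed that in this range
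\[ H^0(X,\Sym^m\Omega_X\otimes\Oo_X(k))=0\qquad\text{for }k<m, \]
and the boundary case $k=m$ was studied by Bogomolov and De Oliveira \cite{BDO}. On the other hand, $\Omega_X(2)$ is always globally generated. The nef and pseudoeffective thresholds therefore lie between $1$ and $2$. Exact values are known in some cases of low degree. For instance, Gounelas and Ottem \cite{GO} used the birational geometry of hyperk\"ahler fourfolds to show that the pseudoeffective threshold of a very general quartic surface is $4/3$. To our knowledge, the behavior of the two thresholds in large degree had not been determined, even for surfaces in $\P^3$.

Our first main result determines both limits, in every dimension and every codimension $c<n$.

\begin{theorem}\label{cotangent}
Let $X\subseteq\P^N$ be a general complete intersection of dimension $n>N/2$.
\begin{enumerate}
\item If $d\geq100cN$, then $\Omega_X(t)$ is ample for all
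\[ t\geq\frac{2n}{N}+11\sqrt{\frac{c}{Nd}}. \]
\item There are constants $K$ and $d_0$, depending only on $N$, such that for $d\geq d_0$ and $t\leq 2n/N-K/\sqrt d$, the twist $\Omega_X(t)$ is not pseudoeffective. In particular,
\[ H^0(X,\Sym^m\Omega_X\otimes\Oo_X(k))=0\qquad\text{for }m\geq1\text{ and }k\leq\Big(\frac{2n}{N}-\frac K{\sqrt d}\Big)m. \]
\end{enumerate}
\end{theorem}

The variety $\P(\Omega_X)$ is the divisor of nonreduced subschemes in the Hilbert scheme $X^{[2]}$, and the same problem can be posed for the whole Hilbert scheme. Let $\delta$ be half the class of this divisor, and let $H^{[2]}$ be the class of the locus of subschemes meeting a hyperplane. When $X$ has Picard rank one, the nef cone of $X^{[2]}$ is spanned by $H^{[2]}$ and a class of the form $tH^{[2]}-\delta$, and the pseudoeffective cone is spanned by $\delta$ and another class of this form.

For a very general surface of degree $d\geq4$ in $\P^3$, Bolognese, Huizenga, Lin, Riedl, Schmidt, Woolf, and Zhao \cite{BHL} computed the nef cone of $X^{[k]}$ for $k\geq d-1$ using Bridgeland stability. Raha \cite{Raha} obtained results for $k=d-2$ and some smaller values of $k$. Our second main result treats the opposite extreme, where $k=2$ and the degrees are large. For $n>c$, the polynomial
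\[ \Phi(t)=\binom{2n}{n}t^{2n}-\binom{2n}{n-c}(2t-1)^{n-c} \]
has exactly one root $\rho$ greater than $n/N$, and $\rho<1$ (see Lemma \ref{root}).

\begin{theorem}\label{hilbert}
Fix $n>c\geq1$ and a real number $t\neq\rho$. Let $X\subseteq\P^{n+c}$ be a general complete intersection of dimension $n$ with $d$ sufficiently large. Then $tH^{[2]}-\delta$ is ample on $X^{[2]}$ if $t>\rho$, and is not pseudoeffective if $t<\rho$.
\end{theorem}

\begin{example}
For general surfaces in $\P^3$, both thresholds of $\Omega_X$ tend to $4/3$. Both thresholds of $X^{[2]}$ tend to the largest real root $\rho=0.785\ldots$ of $3t^4-4t+2$. For general hypersurfaces in $\P^N$ with $N\geq3$, the thresholds of $\Omega_X$ tend to $2-2/N$.
\end{example}

In both theorems, the critical value of $t$ is a zero of the leading term of the top self-intersection number. The difficulty is to show that no curve is negative above that value. To do this we differentiate sections with respect to the equations of $X$. This is the variational method of Clemens \cite{Clemens}, Ein \cite{Ein}, Voisin \cite{Voisin}, and Siu \cite{Siu}, which Brotbek \cite{Brotbek} applied to cotangent bundles of complete intersections. Each derivative costs a fixed twist, so a sharp result requires sections that vanish to very small order along the curve.

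We find such sections on a linear family of complete intersections of fixed dimension, and we arrange for their degree in the parameters of the family to be small. In Section \ref{sec:curves} we show that this degree bounds the number of derivatives needed. The sections themselves are produced by Riemann--Roch in Sections \ref{sec:cotangent} and \ref{sec:hilbert}. Differentials on the total space of a family of hypersurfaces were also used by Mourougane \cite{Mourougane}. A different way to control their base loci, by varying the dimension of $X$, is due to Riedl and Yang \cite{RY}.

\section{Background on Pairs of Points and Tangent Directions}\label{sec:background}

We work over $\C$, and refer to \cite{PAG} for standard facts about positivity. Line bundles are often written additively. Throughout, $n>c\geq1$ and all $d_i\geq2$. We set
\[ N=n+c,\qquad j=n-c,\qquad \tau=\frac{2n}N=1+\frac jN,\qquad q=2N-1. \]

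Let $Y$ be the blow-up of $\P^N\times\P^N$ along the diagonal. Its points are triples $(x_1,x_2,\ell)$, where $\ell$ is a line through $x_1$ and $x_2$. The exceptional divisor $F=\P(\Omega_{\P^N})$ is the locus $x_1=x_2$. The group $G=\GL_{N+1}$ acts on $Y$ with the two orbits $F$ and $Y\setminus F$. Let $H_1,H_2$ be the two hyperplane classes, and let
\[ \sigma=H_1+H_2-F \]
be the pullback of the Pl\"ucker class from the Grassmannian of lines. The classes $H_i$, $-F$, and $\sigma$ restrict on $F$ to $H$, $\xi$, and $\xi+2H$ respectively. The class $\xi+tH$ is ample on $F$ for $t>2$.

Let $S=\bigoplus_{i=1}^cH^0(\P^N,\Oo(d_i))$. A point $y=(x_1,x_2,\ell)$ determines the length two subscheme $x_1+x_2$ of $\ell$. Restriction of forms to this subscheme gives an exact sequence of $G$-equivariant vector bundles
\[ 0\to M\to S\otimes\Oo_Y\to\Ee\to0. \]
The bundle $\Ee$ has rank $2c$, and is filtered by line bundles with classes $d_iH_1$ and $d_iH_2-F$ for $i=1,\dots,c$.

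\begin{lemma}\label{kernel}
The bundle $M$ is a quotient of a direct sum of copies of $\Oo(-\sigma)$ and $\Oo(-H_1-H_2)$.
\end{lemma}

\begin{proof}
Let $R$, $R_1$, and $R_2$ be the bundles of linear forms vanishing on $\ell$, $x_1$, and $x_2$ respectively. The homogeneous ideal of $x_1+x_2$ is generated by the fibers of $R$ and $R_1\otimes R_2$, so $M$ is a quotient of a sum of copies of these two bundles. Both $R(\sigma)\simeq\bigwedge^{N-2}R^*$ and $R_i(H_i)$, which is the pullback of $\Omega_{\P^N}(2)$, are globally generated.
\end{proof}

Let $Z$ denote either $Y$ or $F$. Each $f\in S$ gives a section of $\Ee$, with zero scheme $Z_f\subseteq Z$. If $f$ defines a smooth complete intersection $X$, then $F_f=\P(\Omega_X)$, and $Y_f$ is the blow-up of $X\times X$ along the diagonal. The latter is a double cover of $X^{[2]}$, under which $tH^{[2]}-\delta$ pulls back to $t(H_1+H_2)-F$.

For a linear subspace $T\subseteq S$ of dimension $q+1$, write $|T|\simeq\P^q$ for its space of lines and $\zeta$ for the hyperplane class on $|T|$. Define
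\[ Z_T=\{(y,[f])\in Z\times|T|\ :\ f\in M_y\}, \]
the zero scheme of a section of $\Ee(\zeta)$. The corresponding variety for $T=S$ is a projective bundle over $Z$ and maps onto $|S|$. By Bertini's theorems (\cite{PAG} Section 3.3), the preimage of a general linear subspace of $|S|$ of positive dimension is smooth and irreducible. In particular this holds for $Z_T$ with $T$ general, and then $Z_T$ has codimension $2c$. Thus $\dim Y_T=2n+q$, $\dim F_T=2n-1+q$, and
\begin{equation}\label{classes}
\begin{split}
[Y_T]&=\prod_{i=1}^c(d_iH_1+\zeta)(d_iH_2-F+\zeta),\\
[F_T]&=\prod_{i=1}^c(d_iH+\zeta)(d_iH+\xi+\zeta)
\end{split}
\end{equation}
in $Y\times|T|$ and $F\times|T|$ respectively. Setting $\zeta=0$ gives the classes of $Y_f$ and $F_f$.

\begin{lemma}\label{numbers}
For $0\leq k\leq N$, the number $p_k(t)=(\xi+tH)^{N-1+k}H^{N-k}$ on $F$ is
\begin{equation}\label{pk}
p_k(t)=\binom{N+k-1}{k}(t-1)^{k-1}\Big(t-1-\frac kN\Big),
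\end{equation}
where $p_0=1$. Moreover,
\begin{equation}\label{integral}
2n\int_0^1(v\xi+2tH)^{2n-1}H^{2c}\,dv=\binom{2n}{j}(2t-1)^j,
\end{equation}
and on $Y$ we have $(t(H_1+H_2)-F)^{2n}(H_1H_2)^c=\Phi(t)$.
\end{lemma}

\begin{proof}
By the Euler sequence, $p_k(t)$ is the coefficient of $z^k$ in the series $(1-tz)/(1-(t-1)z)^{N+1}$. This gives (\ref{pk}). Taking $k=j$ and homogenizing, we find
\[ (v\xi+2tH)^{2n-1}H^{2c}=\frac1N\binom{2n-1}{j}\frac{\partial}{\partial v}\Big(v^N(2t-v)^j\Big), \]
which gives (\ref{integral}). Finally, $(t(H_1+H_2)-vF)^{2n}(H_1H_2)^c$ equals $\binom{2n}nt^{2n}$ at $v=0$, and its derivative in $v$ is $-2n$ times the integrand in (\ref{integral}).
\end{proof}

\section{Curves and Linear Families}\label{sec:curves}

In this section, we show that a single section on $Z_T$ bounds from below the degrees of curves on a very general $Z_f$. No information about its zero locus is required. Let $Z^\circ$ be the dense $G$-orbit in $Z$, so that $F^\circ=F$ and $Y^\circ=Y\setminus F$.

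\begin{proposition}\label{transfer}
Let $L$ be a line bundle on $Z$ and $e\geq0$ an integer. Suppose that $H^0(Z_T,L+e\zeta)\neq0$ for general $T$. Then for very general $f\in S$, every irreducible curve $C\subseteq Z_f$ meeting $Z^\circ$ satisfies
\[ L\cdot C+e\max\{\sigma\cdot C,\ (H_1+H_2)\cdot C\}\geq0. \]
\end{proposition}

\begin{proof}
The relative Hilbert scheme of the family $\{Z_f\}$ has countably many components. Since $f$ is very general, $C$ therefore belongs to a flat family of integral curves $C_u\subseteq Z_{f(u)}$ meeting $Z^\circ$, where $u$ ranges over an irreducible variety $U$ that dominates $S$. Replacing $U$ by $G\times\C^*\times U$, we may assume that the family is stable under $G$ and under scaling of $f(u)$. All the curves $C_u$ are numerically equivalent to $C$ in $Z$.

Let $\Cc$ be the closure of $\bigcup_uC_u\times\{f(u)\}$ in the total space $\{(y,g):g\in M_y\}$ of $M|_Z$. It is irreducible, of dimension at least $\dim S+1$. As $G$ is transitive on $Z^\circ$, the fiber $\Cc_y$ over each $y\in Z^\circ$ is a cone in $S$ of codimension at most $\dim Z-1\leq q$. It therefore contains a nonzero vector of every $(q+1)$-dimensional subspace $T$. Consider
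\[ I=\{(y,g,T)\ :\ 0\neq g\in M_y\cap T\},\qquad I_\Cc=\{(y,g,T)\in I\ :\ (y,g)\in\Cc\}. \]
Both are Grassmannian bundles over irreducible varieties, so they are irreducible. We have just shown that $I_\Cc$ dominates $Z\times\Gr(q+1,S)$, and hence so does $I$.

By cohomology and base change, we can choose nonzero sections $s_T\in H^0(Z_T,L+e\zeta)$ depending algebraically on $T$ in a dense open set $\Gr^\circ\subseteq\Gr(q+1,S)$. For fixed $y$ and $T$, the function $s_T(y,\cdot)$ is a form of degree $e$ on the vector space $M_y\cap T$, with values in $L_y$. These sections are nonzero on a dense open subset of $I$, so this form is nonzero for general $(y,T)$. Since $I_\Cc$ dominates $Z\times\Gr(q+1,S)$, the form $s_T(y,\cdot)$ is also nonzero for a general point $(y,g,T)$ of $I_\Cc$. In particular, it vanishes at $g$ to order at most $e$.

Now fix a general subspace $T_0\subseteq S$ of dimension $q$. Let $S^\circ\subseteq S$ be the dense open set of those $g$ for which $T_0+\C g\in\Gr^\circ$, and define
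\[ s(y,g)=s_{T_0+\C g}(y,g)\qquad\text{for }g\in M_y\cap S^\circ. \]
Expand $s$ along the fibers of $M$, as
\[ s(y,g+h)=\sum_{\mu\geq0}s_\mu(y,g)(h),\qquad h\in M_y, \]
with $s_\mu(y,g)$ homogeneous of degree $\mu$ in $h$. Each $s_\mu$ is a regular section of the pullback of $\Sym^\mu M^*\otimes L$ on the open set $g\in S^\circ$.

Let $(y,g)$ be a general point of $\Cc$ and put $T=T_0+\C g$. Then $(y,g,T)$ is a general point of $I_\Cc$. For $g'\in M_y\cap T$ near $g$ we have $T_0+\C g'=T$, and so $s(y,g')=s_T(y,g')$. It follows that $s_\mu(y,g)\neq0$ for some $\mu\leq e$.

For general $u\in U$, the restriction of this $s_\mu$ to the complete curve $C_u\times\{f(u)\}$ is thus a nonzero section of $\Sym^\mu M^*\otimes L$. By Lemma \ref{kernel}, this bundle is a subbundle of a direct sum of line bundles
\[ L+a\sigma+(\mu-a)(H_1+H_2),\qquad0\leq a\leq\mu. \]
One of them must have nonnegative degree on $C_u$. As $\sigma$ and $H_1+H_2$ are nef and $\mu\leq e$, the inequality follows.
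\end{proof}

\section{Cotangent Bundles of Complete Intersections}\label{sec:cotangent}

We now construct sections on $F_T$ whose degree in $\zeta$ is small. The first step reduces this to the sign of an intersection number. Ottem \cite{Ottem} uses the same kind of argument for hypersurfaces in $\P^1\times\P^n$.

\begin{lemma}\label{sections}
Let $t>1$ and $\kappa>0$ be rational, and put $D=2n-1+q$. Suppose that
\[ Q(t,\kappa):=(\xi+tH+\kappa\zeta)^D\cdot[F_T] \]
is positive. Then for $m$ sufficiently large and divisible, $H^0(F_T,m(\xi+tH+\kappa\zeta))\neq0$ for general $T$.
\end{lemma}

\begin{proof}
For integers $b\geq a\geq1$, the Euler sequence gives an exact sequence
\[ 0\to\Sym^a\Omega_{\P^N}\otimes\Oo(b)\to\Sym^a\C^{N+1}\otimes\Oo(b-a)\to\Sym^{a-1}\C^{N+1}\otimes\Oo(b-a+1)\to0. \]
Hence $H^i(F\times|T|,a\xi+bH+e\zeta)=0$ for $i\geq2$ whenever $b\geq a\geq1$ and $e\geq0$. Twist the Koszul resolution of $\Oo_{F_T}$ by $m(\xi+tH+\kappa\zeta)$. For large $m$, all of its terms are filtered by line bundles of this form. Therefore $m(\xi+tH+\kappa\zeta)$ has no cohomology on $F_T$ in degrees $i\geq2$, and
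\[ h^0\geq\chi=Q(t,\kappa)\frac{m^D}{D!}+O(m^{D-1}).\qedhere \]
\end{proof}

\begin{lemma}\label{positive}
Suppose that $d\geq100cN$, and put $\varepsilon=\sqrt{c/(Nd)}$. Then $Q(\tau+6.5\,\varepsilon,\,2\varepsilon)>0$.
\end{lemma}

\begin{proof}
Put $\eta=6.5\,\varepsilon$, $\kappa=2\varepsilon$, $t=\tau+\eta$, and $\alpha=\xi+tH$. We have $N\varepsilon\leq1/10$. Since $N\geq3$, we also have $\varepsilon\leq1/30$ and $d\geq300$. In particular $\eta<1/N$, so $0<t-1<(j+1)/N<1$.

Substituting $\xi=\alpha-tH$ in (\ref{classes}) gives
\[ [F_T]=\prod_{i=1}^cd_i(d_i-t)\cdot\sum_{a+b\leq2c}\gamma_{ab}\,\alpha^a\zeta^bH^{2c-a-b}. \]
Here $\gamma_{00}=1$, and $\gamma_{ab}$ is nonnegative and at most the coefficient of $x^ay^b$ in $\big(1+\frac{x+y}{d-2}\big)^{2c}$. The individual terms of $Q$ are
\[ (\alpha+\kappa\zeta)^D\alpha^a\zeta^bH^{2c-a-b}=\binom D{q-b}\kappa^{q-b}\,p_{j+a+b}(t). \]

We compare each of these with the term $a=b=0$. First,
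\[ \binom D{q-b}\leq\Big(\frac q{2n}\Big)^b\binom Dq\leq2^b\binom Dq. \]
Second, by (\ref{pk}) we can write $p_{j+i}(t)=B_i\cdot(\eta-i/N)$ with $B_i>0$, where
\[ \frac{B_{i+1}}{B_i}=(t-1)\frac{N+j+i}{j+i+1}\leq\frac{j+1}N\cdot\frac{N+j}{j+1}\leq2. \]
Thus $p_j(t)=B_0\eta$, and $p_{j+i}(t)\geq-2^iB_0\,i/N$ for $i\geq1$. Setting $w=2c(2+4/\kappa)/(d-2)$, we obtain
\begin{align*}
\frac{Q(t,\kappa)}{\binom Dq\kappa^qB_0\prod_id_i(d_i-t)}
&\geq\eta-\frac1N\sum_{a,b}(a+b)\gamma_{ab}\,2^a\Big(\frac4\kappa\Big)^b\\
&\geq\eta-\frac wN\Big(1+\frac w{2c}\Big)^{2c-1}\ \geq\ \eta-\frac{w\exp(w)}N.
\end{align*}
Since $c=\varepsilon^2Nd$, we have
\[ w=4N\varepsilon(1+\varepsilon)\frac d{d-2}\leq4.2\,N\varepsilon\leq0.42. \]
So $w\exp(w)/N\leq4.2\exp(0.42)\,\varepsilon<6.5\,\varepsilon=\eta$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cotangent}]
By Lemma \ref{positive} and continuity, there are rational numbers $t>1$ and $\kappa>0$ with $Q(t,\kappa)>0$ and $t+2\kappa<\tau+11\varepsilon$. By Lemma \ref{sections}, we may apply Proposition \ref{transfer} with $Z=F$, $L=m(\xi+tH)$, and $e=m\kappa$. So for very general $X$, every irreducible curve $C\subseteq\P(\Omega_X)$ satisfies
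\[ (\xi+tH)\cdot C+\kappa\max\{(\xi+2H)\cdot C,\ 2H\cdot C\}\geq0. \]
If $\xi\cdot C<0$, this says that $(\xi+(t+2\kappa)H)\cdot C\geq0$. If $\xi\cdot C\geq0$, the same inequality is clear. Hence $\Omega_X(t+2\kappa)$ is nef, and every larger twist is ample. Choose a rational number $t'$ with $t+2\kappa<t'\leq\tau+11\varepsilon$. Ampleness is open in families, so $\Omega_X(t')$ is ample for general $X$. This proves the first part.

For the second part, put $t_1=\tau+11\varepsilon$ and $\alpha=\xi+t_1H$. If $\xi+tH$ is pseudoeffective on $F_f$, then its product with $\alpha^{2n-2}$ is nonnegative, because $\alpha$ is ample. That is,
\[ (t_1-t)\,\alpha^{2n-2}H\cdot[F_f]\leq\alpha^{2n-1}\cdot[F_f]. \]
By (\ref{classes}), $[F_f]/\prod d_i^2=H^{2c}+O(1/d)$, with constants depending only on $N$. The inequality becomes
\[ (t_1-t)\big(p_{j-1}(t_1)+O(1/d)\big)\leq p_j(t_1)+O(1/d). \]
Now $p_{j-1}(\tau)>0$ and $p_j(\tau)=0$ by (\ref{pk}), and $t_1-\tau=O(1/\sqrt d)$. For large $d$ it follows that $t\geq\tau-O(1/\sqrt d)$.
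\end{proof}

\section{Hilbert Squares}\label{sec:hilbert}

We turn to the classes $\alpha_t=t(H_1+H_2)-F$ on $Y$. The argument of Lemma \ref{sections} does not apply to them, since their multiples can have second cohomology. Instead, we count the conditions imposed by vanishing along the diagonal, and use Theorem \ref{cotangent} to bound their number. We begin by locating the critical value of $t$.

\begin{lemma}\label{root}
The polynomial $\Phi$ has exactly one root $\rho>n/N$. We have $\rho<1$ and $\Phi'(\rho)>0$, and $\Phi(t)>0$ for $t>\rho$.
\end{lemma}

\begin{proof}
The logarithmic derivative of $t^{2n}/(2t-1)^j$ is positive for $t>n/N$, and $\Phi(1)>0$. So it suffices to show that $\Phi(n/N)<0$. With $a_k=k^k/k!$, we have
\[ \Phi(n/N)=\frac{(2n)!}{N^{2n}}\,(a_n^2-a_{n-c}\,a_{n+c}). \]
This is negative because the ratios $a_{k+1}/a_k=(1+1/k)^k$ are strictly increasing.
\end{proof}

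\begin{proposition}\label{squaresections}
Fix rational numbers $t\in(\rho,1)$ and $\kappa>0$. If $d$ is sufficiently large, then there is an $m>0$ such that $H^0(Y_T,m(\alpha_t+\kappa\zeta))\neq0$ for general $T$.
\end{proposition}

\begin{proof}
By semicontinuity, it is enough to treat a very general $T$. Let $f\in T$ be general, and put $\Pi=\prod d_i^2$. Below, $m$ is sufficiently divisible, and the constants in $O(1/d)$ depend only on $N$, $t$, and $\kappa$.

Write $P=t(H_1+H_2)+\kappa\zeta$ and $L_k=k\xi+2tmH+\kappa m\zeta$. Filtering by the order of vanishing along $F_T$ gives
\begin{equation}\label{count}
h^0(Y_T,m(P-F))\geq h^0(Y_T,mP)-\sum_{k=0}^{m-1}h^0(F_T,L_k).
\end{equation}
The class $P$ is nef, and $[Y_T]/\Pi=(H_1H_2)^c+O(1/d)$. By asymptotic Riemann--Roch,
\begin{equation}\label{first}
\lim_{m\to\infty}\frac{h^0(Y_T,mP)}{\Pi\,m^{2n+q}}=\frac{\kappa^q}{q!\,(2n)!}\binom{2n}nt^{2n}+O(1/d).
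\end{equation}

To estimate the sum in (\ref{count}), we first bound the order $\nu$ to which a nonzero section of $L_k$ can vanish along the fiber $F_f\subseteq F_T$. Let $W\subseteq F_T$ be the preimage of a general line through $[f]$ in $|T|$. This is a general line in $|S|$, so $W$ is irreducible of dimension $2n$. The section stays nonzero on $W$, and it vanishes to order at least $\nu$ along the divisor $F_f\subseteq W$. The class $A=\xi+4H$ is ample on $F$, and $mA+\kappa m\zeta-L_k$ is nef for $0\leq k\leq m$. Therefore
\[ \nu\,A^{2n-1}\cdot F_f\ \leq\ L_k\cdot A^{2n-1}\cdot W\ \leq\ m\,A^{2n}\cdot W+\kappa m\,A^{2n-1}\cdot F_f. \]
The pushforward of $[W]$ to $F$ is the coefficient of $\zeta$ in the formula (\ref{classes}) for $[F_T]$, so $A^{2n}\cdot W/\Pi=O(1/d)$. Also $A^{2n-1}\cdot F_f/\Pi$ tends to the positive number $A^{2n-1}H^{2c}$. We conclude that $\nu\leq\kappa'm$, where $\kappa'=\kappa+O(1/d)$ is independent of $k$ and $m$.

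The normal bundle of $F_f$ in $F_T$ is trivial of rank $q$. Filtering by the order of vanishing along $F_f$ now gives
\[ h^0(F_T,L_k)\leq\binom{\lfloor\kappa'm\rfloor+q}{q}\,h^0(F_f,k\xi+2tmH). \]
Since $2t>\tau$, Theorem \ref{cotangent} shows that $\xi+2tH$ is ample on $F_f$ for large $d$. So $k\xi+2tmH$ is nef on $F_f$ for all $0\leq k\leq m$. By Fujita's vanishing theorem (\cite{PAG} Theorem 1.4.35), there is a very ample $A_0$ on $F_f$ such that $h^0(L)\leq h^0(L+A_0)=\chi(L+A_0)$ for every nef line bundle $L$. Hence, for a fixed multidegree and uniformly in $k$,
\[ h^0(F_f,k\xi+2tmH)\leq\frac{(k\xi+2tmH)^{2n-1}\cdot F_f}{(2n-1)!}+O(m^{2n-2}). \]
Summing over $k$ and using (\ref{integral}), we obtain
\begin{equation}\label{second}
\limsup_{m\to\infty}\frac1{\Pi\,m^{2n+q}}\sum_{k=0}^{m-1}h^0(F_T,L_k)\leq\frac{\kappa^q}{q!\,(2n)!}\binom{2n}j(2t-1)^j+O(1/d).
\end{equation}
The difference between the right sides of (\ref{first}) and (\ref{second}) is
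\[ \frac{\kappa^q}{q!\,(2n)!}\,\Phi(t)+O(1/d). \]
By Lemma \ref{root} this is positive for large $d$, and then (\ref{count}) gives a nonzero section for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}]
Since $Y_f\to X^{[2]}$ is finite and surjective, it suffices to prove the corresponding statements for $\alpha_t$ on $Y_f$.

Suppose first that $t>\rho$. Choose rational numbers $t_0\in(\rho,1)$, $\kappa>0$, and $t_1$ with $t_0+\kappa<t_1\leq t$. Let $d$ be large and $f$ very general, and let $C\subseteq Y_f$ be an irreducible curve. If $C\not\subseteq F$, then $F\cdot C\geq0$, so $\sigma\cdot C\leq(H_1+H_2)\cdot C$. Propositions \ref{squaresections} and \ref{transfer} then give $\alpha_{t_0+\kappa}\cdot C\geq0$. If $C\subseteq F$, then
\[ \alpha_{t_0+\kappa}\cdot C=(\xi+2(t_0+\kappa)H)\cdot C>0 \]
by Theorem \ref{cotangent}, because $2t_0>\tau$. Thus $\alpha_{t_0+\kappa}$ is nef on $Y_f$. Since $\alpha_s$ is ample on $Y$ for $s>1$, it follows that $\alpha_{t_1}$ is ample on $Y_f$. By openness this holds for general $f$, and then $\alpha_t$ is ample as well.

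Now suppose that $t<\rho$. By Lemma \ref{root}, we can choose $s>\rho$ so close to $\rho$ that
\[ \Phi(s)-\frac{s-t}{2n}\,\Phi'(s)<0. \]
By (\ref{classes}) and Lemma \ref{numbers}, this number is the limit of $\alpha_s^{2n-1}\alpha_t\cdot[Y_f]/\prod d_i^2$ as $d\to\infty$. For large $d$ the class $\alpha_s$ is ample on $Y_f$, so $\alpha_t$ is not pseudoeffective.
\end{proof}

Our results give the limits of the thresholds, and leave open their exact values for a fixed multidegree. For a surface of degree $d$ in $\P^3$, we have
\[ (\xi+tH)^3\cdot[F_f]=d\,\big(3t^2+3(d-4)t+10-4d\big), \]
whose largest root is $4/3+O(1/d)$. It would be interesting to know whether this root is exactly the nef threshold of $\Omega_X$ for a very general surface of large degree. The loss in Proposition \ref{transfer} prevents our argument from deciding this.

\end{document}
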